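# Robust PCA without Incoherence

Claude

*Autonomous unpublished manuscript*

A nearly low rank matrix can be ruined by a few arbitrarily large errors in each row and column. Robust PCA asks for an efficient way to remove them. The known recovery algorithms need the low rank part to be incoherent, or at least to have small entries. We study the problem for a matrix of rank $k$ with no such assumption, when an adversary alters up to $t$ entries of every row and column and adds dense noise. We show the following results:

- A deterministic polynomial time algorithm recovers the low rank part, up to a constant times the noise, on all but $O(kt)$ rows and columns. Every estimator must lose $\Omega(kt)$ of them.

- For every input matrix, we find a decomposition whose error is within a factor $1+\varepsilon$ of the best one. It has rank $O(kt/\varepsilon)$, and its sparse part has $O(t/\varepsilon)$ entries per row and column.

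- The same method gives relative error guarantees for low rank approximation with missing entries and for least squares factor analysis. The earlier polynomial time guarantees for these problems had additive error.

## 1 Introduction

Principal component analysis copes well with noise that is spread over the data, but one large error can move its output arbitrarily far. *Robust PCA* (Candès et al., 2011; Chandrasekaran et al., 2011) models such errors by a sparse matrix. Call a row or a column a *line*, and let the *degree* of a matrix be the largest number of nonzero entries in a line. We observe $A\in\mathbb R^{n\times m}$ of the form

$$A=L^*+S^*+E,\qquad \operatorname{rank}L^*\le k,\quad \deg S^*\le t,\quad \|E\|_F\le \nu . \tag{1}$$

The positions and sizes of the entries of $S^*$ are unknown and arbitrary.

The decomposition need not be unique, since a matrix can be both sparse and of low rank. The standard remedy is to assume that $L^*$ is *$\mu$-incoherent*: for $n=m$, the projections onto its row and column spaces have diagonal entries at most $\mu k/n$. Recovery is then possible in polynomial time when $t\le cn/(\mu k)$ (Hsu et al., 2011; Netrapalli et al., 2014). A single dominant row makes $\mu k/n$ close to one, and these theorems then tolerate no errors at all.

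*What can be done in polynomial time for an arbitrary $L^*$?* We consider two versions of this question. The first asks how much of $L^*$ can be recovered. The second makes no promise about $A$ and asks to approximate

$$\mathrm{OPT}=\inf\big\{\|A-L-S\|_F^2:\ \operatorname{rank}L\le k,\ S\in\mathcal S\big\}, \tag{2}$$

where $\mathcal S$ is a class of sparse matrices.

**Problem motivation.** When $\mathcal S$ fixes the support, (2) is low rank approximation with missing entries. When that support is the diagonal, it is least squares factor analysis without sign constraints. When $\mathcal S$ bounds the number of nonzero entries, it is a noisy form of matrix rigidity (Valiant, 1977). Exact optimization is NP-hard already in rank one for missing entries and for rigidity (Gillis and Glineur, 2011; Gillis and Vavasis, 2018), so we allow slack in the rank and the sparsity. We insist on *relative* error. An additive term $\varepsilon\|A\|_F^2$ says little when the corruptions, or the leading singular values, are much larger than the noise.

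**Connection to adversarially robust projections.** Awasthi, Chatziafratis, Chen and Vijayaraghavan (2019) look for subspaces that resist small $\ell_q$ perturbations, for $q\ge2$. They relax a projection to a matrix $0\preceq X\preceq I$ of bounded trace and bounded $q\to q^*$ norm. This norm is monotone on positive semidefinite matrices, so it survives truncation of the spectrum of $X$. They treat sparse unbounded errors as a different model and do not address it.

Our analysis has a similar relaxed projection, at $q=1$. There the monotone norm is $\|X\|_{1\to\infty}=\max_iX_{ii}$, which is exactly incoherence. Our data need not have a good incoherent subspace, so the algorithm creates one by rescaling lines.

## 2 Our Results

It is useful to think of a square matrix with $kt$ a small multiple of $n$. This is the range that the earlier theorems reach for $\mu=O(1)$.

### 2.1 Algorithmic Guarantees for Arbitrary Low Rank Matrices

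#### 2.1.1 Recovery outside few lines

**(Informal) Theorem 2.1.** *Given $A,k,t,\nu$, a polynomial time algorithm outputs $\widehat L$ of rank $O(k)$ and $\widehat S$ of degree $O(t)$. For every decomposition (1), there are $O(kt)$ lines outside of which*

$$\|\widehat L-L^*\|_F+\|\widehat S-S^*\|_F=O(\nu).$$

*This remains true if a further $kt$ lines of $A$ are corrupted arbitrarily.*

See Theorem B.1 for the formal statement. The constants are absolute. In particular, they do not depend on the condition number of $L^*$ or on the size of the corruptions. Proposition D.1 shows that losing $\Omega(kt)$ lines is unavoidable, whatever the running time. So the recovery question is settled up to constant factors.

#### 2.1.2 Approximation in the worst case

**(Informal) Theorem 2.2.** *For every $A$ and $\varepsilon\in(0,1]$, a polynomial time algorithm finds $L,S$ with $\|A-L-S\|_F^2\le(1+\varepsilon)\mathrm{OPT}$, up to an exponentially small additive term. The output has the following size.*

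| | Class $\mathcal S$ | Rank of $L$ | Sparse part $S$ |
|---|---|---|---|
| (a) | degree at most $t$ | $O(kt/\varepsilon)$ | degree $O(t/\varepsilon)$ |
| (b) | supported on a given set of degree at most $t$ | $O(kt/\varepsilon)$ | supported on the same set |
| (c) | at most $s$ nonzero entries, where $s\ge k$ | $O(\sqrt{ks}/\varepsilon)$ | $O(s/\varepsilon)$ nonzero entries |

See Theorem C.1. We do not prove that these ranks are the smallest attainable in polynomial time. Our constants are large, and we have not tried to optimize them.

### 2.2 Applications to Missing Data and Factor Analysis

**1. Missing entries.** Suppose each line has at most $t$ missing entries. Musco, Musco and Woodruff (2021) obtain rank $O(kt/\varepsilon)$ with squared error $\mathrm{OPT}+\varepsilon\|A\|_F^2$ on the observed entries. Case (b) gives the same rank with error $(1+\varepsilon)\mathrm{OPT}$. Case (a) gives this rank and error even when the bad positions are unknown.

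**2. Factor analysis.** Taking the diagonal in case (b) gives a $(1+\varepsilon)$-approximation to the best "rank $k$ plus diagonal" fit, with rank $O(k/\varepsilon)$. For symmetric $A$, symmetrizing $L$ at most doubles its rank and does not increase the error. We do not guarantee that $L$ is positive semidefinite.

### 2.3 Proof Sketches and Technical Overview

We pass to a symmetric matrix and scale it so that $\nu^2\approx k$. The algorithm keeps a sparse matrix $S$ and a diagonal matrix $W\succeq I$ of line weights. From them it forms

$$B=W^{-1}(A-S)W^{-1},\qquad X=B^2(I+B^2)^{-1}.$$

The matrix $X$ is a relaxed projection onto the directions in which $B$ exceeds the noise level. We run local search on the potential

$$\Phi=\tfrac12\log\det(I+B^2)+\tfrac\gamma2\sum_i\log w_i,\qquad \gamma=\Theta(1/t).$$

Changing a weight lowers $\Phi$ unless $\|X\|_{1\to\infty}\le\gamma$ and every line with $w_i>1$ has $X_{ii}=\Omega(\gamma)$. Changing $S$ lowers $\Phi$ unless the gradient of $\Phi$ is small on the support of $S-S^*$. Weights can fall as well as rise, so a line that is set aside at one scale can return at a finer one.

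The potential is not convex, but we show that *every* stopping point has $\operatorname{tr}X=O(k)$. Let $\beta$ measure the weighted difference between $S$ and $S^*$, with the contribution of each line capped. We prove two inequalities.

1. A relaxed projection with small $1\to\infty$ norm cannot absorb sparse vectors. This gives $\beta\le1.1\operatorname{tr}X+\text{lower order terms}$.
2. The small gradient gives $\operatorname{tr}X\le\frac5{16}\beta+\text{lower order terms}$.

Together they bound both quantities by $O(k)$. Hence only $O(k/\gamma)=O(kt)$ lines have been reweighted, and truncating $X$ at $1/2$ gives rank $O(k)$ on the others. The residual then has norm $O(\nu)$. An additive error method applied to it yields Theorem 2.2.

### 2.4 Related Work

*Weakening incoherence.* Agarwal et al. (2012) instead bound the entries of $L^*$, and their error depends on that bound. Zhang et al. (2015) allow uneven leverage scores for random corruptions. For matrix completion from random samples, Kelner et al. (2023) recover most rows and columns without incoherence. Their guarantee is the closest in form to Theorem 2.1, but their missing positions are random and known.

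*Worst-case algorithms.* The additive bound of Musco et al. (2021) is the closest predecessor of Theorem 2.2. The relative error algorithms of Razenshteyn et al. (2016) take time exponential in $k$. Without dense noise, Bringmann et al. (2017) obtain rank $O(k\log n)$ with $O(k^2s\log n)$ altered entries, which is incomparable with case (c). Bhaskara and Kumar (2018) treat the removal of whole columns. We know of no earlier polynomial time algorithm with bounded relative error and the ranks of Theorem 2.2, even for a diagonal sparse part.

*Borrowed tools.* Rescaling rows to cap their leverage is due to Cohen et al. (2015), and Chen et al. (2015) use weighted norms to complete coherent matrices. The log-determinant surrogate for rank is from Fazel et al. (2003). Hard thresholding with an enlarged support follows Jain et al. (2014) and, for robust PCA, Yi et al. (2016). Lemma C.2 is the standard Frank–Wolfe analysis (Jaggi, 2013). Our contribution is the joint potential and the analysis of its stopping points.

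## A Notation and Preliminaries

**Norms and lines.** We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\langle M,M'\rangle=\operatorname{tr}(M^\top M')$. For a set $J$ of lines, $M_{-J}$ is $M$ with those lines set to zero. For a set $\Sigma$ of positions, $M_\Sigma$ is $M$ with all other entries set to zero. The orthogonal projection onto a subspace, or onto a set of coordinates, $J$ is $\Pi_J$.

**Dilation.** The dilation of $M\in\mathbb R^{n\times m}$ is the symmetric matrix $\begin{pmatrix}0&M\\M^\top&0\end{pmatrix}$ of order $p=n+m$. Its indices correspond to the lines of $M$. Dilation preserves the degree, and doubles the rank and the squared Frobenius norm.

**Relaxed projections.** For symmetric $B$, put

$$P=(I+B^2)^{-1},\qquad X=I-P,\qquad H=BP,\qquad \tau=\operatorname{tr}X .$$

**Claim A.1.** *Suppose $X_{ii}\le\gamma$ for all $i$. Then:*

1. *$BH=X$, $\|H\|\le\frac12$, $\|H\|_F^2\le\tau$, and $\|H\Pi_J\|_F^2\le\gamma|J|$ for every index set $J$.*
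2. *$x^\top Xx\le\gamma d\,\|x\|^2$ whenever $x$ has at most $d$ nonzero entries.*
3. *If $B$ is the dilation of $B_0$, then at most $\tau$ singular values of $B_0$ are at least $1$. The squares of the others sum to at most $\tau$.*

*Proof.* An eigenvalue $\lambda$ of $B$ gives the eigenvalues $\lambda^2/(1+\lambda^2)$ of $X$ and $\lambda/(1+\lambda^2)$ of $H$. So $\|H\|\le\frac12$ and $H^2\preceq X$. By monotonicity, $\|H^2\|_{1\to\infty}\le\gamma$. This proves (1).

Since $X\succeq0$, all its entries are at most $\gamma$ in absolute value. Hence $x^\top Xx\le\gamma\|x\|_1^2$, which proves (2).

For (3), note that $\tau=\sum_i2\sigma_i^2/(1+\sigma_i^2)\ge\sum_i\min\{1,\sigma_i^2\}$, where the $\sigma_i$ are the singular values of $B_0$. ∎

## B Recovery Guarantees

Let $\mathcal M$ be a set of allowed positions, by default all of them. A *$(k,t,\nu)$-decomposition* of $A$ is an identity $A=L^*+S^*+N^*+E$ in which

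- $\operatorname{rank}L^*\le k$ and $\|E\|_F\le\nu$;
- $S^*$ is supported on $\mathcal M$ and has degree at most $t$;
- $N^*$ is supported on a set $K$ of at most $kt$ lines.

**Theorem B.1.** *There is an absolute constant $C$ for which the following holds. Given a rational matrix $A$, integers $1\le k,t\le p$, a rational $\nu>0$ and the set $\mathcal M$, the algorithm in Figure 1 runs in deterministic polynomial time. It outputs a set $T$ of lines, a matrix $\widehat L$ of rank at most $338k$, and a matrix $\widehat S$ of degree at most $132t$ supported on $\mathcal M$. Both matrices vanish on $T$.*

*For every $(k,t,\nu)$-decomposition of $A$, there is a set $J\supseteq T\cup K$ of at most $Ckt$ lines such that*

$$\|A_{-T}-\widehat L-\widehat S\|_F\le C\nu,\qquad \|(\widehat L-L^*)_{-J}\|_F+\|(\widehat S-S^*)_{-J}\|_F\le C\nu .$$

### B.1 The Algorithm

Set

$$D=132t,\qquad d=133t,\qquad \gamma=\frac1{16d},\qquad r=2k .$$

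Let $\delta$ be the largest power of two with $pD\delta^2\le1$.

In step 2 of the algorithm and in Lemmas B.2–B.5, matrices and sets of positions are identified with their dilations. Given $W=\operatorname{diag}(w)$, write $\widetilde M=W^{-1}MW^{-1}$. The current pair $(S,W)$ defines $B=\widetilde A-\widetilde S$, and hence $P,X,H,\tau$. Call a dilation $Z$ *admissible* if $\widetilde S+Z$ is supported on $\mathcal M$ and has degree at most $D$. Its *gain* is

$$g(Z)=\langle H,Z\rangle-\tfrac12\|Z\|_F^2 .$$

> **Input:** $A$, $k$, $t$, $\nu$ and $\mathcal M$.
>
> 1. Scale $A$ and $\nu$ by a power of two so that $k/4<\nu^2\le k$. Set $S=0$ and $W=I$.
> 2. Apply the following moves, in any order, until none applies.
>    - (a) If $X_{ii}>\gamma$, double $w_i$.
>    - (b) If $X_{ii}<\gamma/12$ and $w_i>1$, halve $w_i$.
>    - (c) Find an admissible $Z$ of largest gain. If $g(Z)>1$, round the entries of $\widetilde S+Z$ to nearest multiples of $\delta$. Call the result $S'$ and set $S=WS'W$.
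> 3. Let $T=\{i:w_i>1\}$ and $\widehat S=S_{-T}$. Let $\widehat L$ be a best rank-$338k$ approximation of the $n\times m$ matrix $(A-S)_{-T}$. Undo the scaling.

*Figure 1: Robust PCA by reweighted local search.*

Step 2 uses exact rational arithmetic. Singular value decompositions, here and in Appendix C, are computed in factored form to polynomially many bits. This keeps the rank bounds exact and affects only the constants in the error bounds.

**Lemma B.2.** *Step 2 stops in polynomial time. When it stops, $X_{ii}\le\gamma$ for all $i$, $X_{ii}\ge\gamma/12$ for all $i\in T$, and $g(Z)\le1$ for all admissible $Z$.*

*Proof.* The three properties are the stopping conditions. We show that every move lowers

$$\Phi=\tfrac12\log\det(I+B^2)+\tfrac\gamma2\sum_i\log w_i$$

by at least $\gamma/12$.

If $B$ is the dilation of $B_0$, the first term equals $\log\det(I+B_0^\top B_0)=\log\det(I+B_0B_0^\top)$. By the matrix determinant lemma, multiplying line $i$ of $B_0$ by $c$ changes this term by $\log(1+(c^2-1)X_{ii})$. So move (a) changes $\Phi$ by at most $-\frac34\gamma+\frac\gamma2\log2$, and move (b) by at most $\frac\gamma4-\frac\gamma2\log 2$. Both numbers are below $-\gamma/12$.

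For move (c), concavity of $\log\det$ and $P\preceq I$ give

$$\tfrac12\log\det\big(I+(B-Z)^2\big)-\tfrac12\log\det(I+B^2)\le\tfrac12\operatorname{tr}\big(P(Z^2-BZ-ZB)\big)\le-g(Z).$$

Also,

$$g(Z)=\tfrac12\|H\|_F^2-\tfrac12\|(\widetilde S+H)-(\widetilde S+Z)\|_F^2 .$$

Thus the best $\widetilde S+Z$ copies $\widetilde S+H$ on a subset of $\mathcal M$ of degree at most $D$ with the largest sum of squares. Finding this subset is a maximum weight bipartite $b$-matching problem. Rounding loses at most $pD\delta^2/8\le\frac18$ of the gain, so $\Phi$ drops by at least $\frac78$.

We always have $\Phi\ge0$, and initially $\Phi=\Phi_0\le\frac p2\log(1+\|A\|^2)$. So there are at most $12\Phi_0/\gamma$ moves. Throughout, $\log w_i\le2\Phi_0/\gamma$ and $\|B\|\le e^{\Phi_0}$, and the entries of $S$ are multiples of $\delta$. All numbers therefore have polynomial bit length. ∎

### B.2 Analysis of a Stopping Point

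Fix a stopping point and a $(k,t,\nu)$-decomposition of the scaled matrix. By moving entries into $N^*$, we may assume that $S^*$ and $E$ vanish on $K$. Let $U$ be the complement of $K$, and put

$$L'=\Pi_U\widetilde{L^*}\Pi_U,\qquad \Delta=\Pi_U(\widetilde{S^*}-\widetilde S)\Pi_U .$$

The matrix $\Delta$ is symmetric and has degree at most $d$. Since $W\succeq I$ and $|K|\le kt$,

$$\Pi_UB\Pi_U=L'+\widetilde E+\Delta,\qquad \operatorname{rank}L'\le r,\qquad \|\widetilde E\|_F^2\le r,\qquad \gamma|K|\le r/4096. \tag{3}$$

Let $\Delta_i$ be the $i$th column of $\Delta$, and define

$$\beta=\sum_i\min\{\|\Delta_i\|^2,\,1/d\}.$$

The first lemma says that errors in the sparse part force $X$ to have large trace.

**Lemma B.3.** $\frac{15}{16}\beta\le(\sqrt\tau+2\sqrt r)^2$.

*Proof.* Choose a diagonal matrix $0\preceq\Gamma\preceq I$, zero on $K$, such that column $j$ of $M=\Delta\Gamma$ has squared norm $\min\{\|\Delta_j\|^2,1/d\}$. Then $\|M\|_F^2=\beta$. Each row of $M$ has at most $d$ nonzero entries, so for every $y$,

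$$\|M^\top y\|^2\le\frac1d\sum_j\ \sum_{i:M_{ij}\ne0}y_i^2\le\|y\|^2 .$$

Hence $\|M\|\le1$.

We next remove the rows in $K$. Put $B_U=\Pi_UB$, $P^\circ=(I+B_UB_U^\top)^{-1}$ and $X^\circ=I-P^\circ$. From $B_U^\top B_U\preceq B^2$ we get $\operatorname{tr}X^\circ\le\tau$ and

$$X^\circ=B_U(I+B_U^\top B_U)^{-1}B_U^\top\ \succeq\ B_UPB_U^\top=\Pi_UX\Pi_U .$$

So $X^\circ-\Pi_UX\Pi_U$ is positive semidefinite, with trace at most $\sum_{i\in K}X_{ii}\le\gamma|K|$.

Let $M'=(P^\circ)^{1/2}M$. Apply Claim A.1(2) to each column of $M$, and use $M=\Pi_UM$ and $\|M\|\le1$. This gives

$$\|M'\|_F^2=\beta-\langle M,XM\rangle-\big\langle M,(X^\circ-\Pi_UX\Pi_U)M\big\rangle\ \ge\ \tfrac{15}{16}\beta-\gamma|K| .$$

For an upper bound, (3) gives $M'=(P^\circ)^{1/2}(B_U-L'-\widetilde E)\Gamma$. Let $Q'$ project onto the column space of $(P^\circ)^{1/2}L'$. Since $\|M'\|\le1$, we have $\|Q'M'\|_F^2\le r$. Moreover,

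$$\|(I-Q')M'\|_F\le\|(P^\circ)^{1/2}B_U\|_F+\|\widetilde E\|_F\le\sqrt{\operatorname{tr}X^\circ}+\sqrt r\le\sqrt\tau+\sqrt r .$$

Therefore $\frac{15}{16}\beta\le2r+(\sqrt\tau+\sqrt r)^2\le(\sqrt\tau+2\sqrt r)^2$. ∎

Call an index $i$ *heavy* if $\|\Delta_i\|^2>1/d$. Call it *crowded* if row $i$ of $S$ has more than $D/2$ nonzero entries in the columns $K$. Those columns contain at most $D|K|$ nonzero entries, so at most $2|K|$ indices are crowded.

Let $\Lambda$ consist of the indices of $U$ that are neither heavy nor crowded, and let $\bar\Lambda=[p]\setminus\Lambda$. Write $\beta=\beta_1+\beta_2$, where $\beta_1$ is the contribution of the heavy indices. Then

$$|\bar\Lambda|\le d\beta_1+3|K|,\qquad \|\Pi_\Lambda\Delta\|_F^2\le\beta_2 . \tag{4}$$

The next lemma uses the stopping condition for move (c).

**Lemma B.4.** $|\langle H,\Pi_\Lambda\Delta\rangle|\le\beta/4+2\sqrt{r\beta}$.

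*Proof.* Let $\Sigma$ and $\Sigma^*$ be the supports of $S$ and $S^*$. The matrix $H_\Sigma$ is admissible and has gain $\frac12\|H_\Sigma\|_F^2$. So $\|H_\Sigma\|_F^2\le2$.

Let $\Sigma^+=\Sigma^*\cap(\Lambda\times\Lambda)$. We make room for these positions. Consider $i\in\Lambda$ such that row $i$ of $S$ has more than $D-t$ nonzero entries. At most $D/2$ of them lie in the columns $K$, and at most $t$ lie in $\Sigma^*$. This leaves at least $D/2-2t=64t$ positions, on which $\Delta_{ij}=-\widetilde S_{ij}$. Mark the $t$ of them with the smallest $|\widetilde S_{ij}|$. Their squares sum to at most $\|\Delta_i\|^2/64$.

Let $\Sigma^-$ consist of all marked positions and their transposes. Then $\Sigma^-\subseteq\Sigma\setminus\Sigma^*$, and $\|\widetilde S_{\Sigma^-}\|_F^2\le\beta_2/32$.

The matrix $Z=H_{\Sigma^+}-\widetilde S_{\Sigma^-}$ is admissible. Indeed, only rows in $\Lambda$ gain entries, each gains at most $t$, and each one that had more than $D-t$ entries loses at least $t$. Hence

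$$1\ge g(Z)=\tfrac12\|H_{\Sigma^+}\|_F^2-\langle H,\widetilde S_{\Sigma^-}\rangle-\tfrac12\|\widetilde S_{\Sigma^-}\|_F^2\ \ge\ \tfrac12\|H_{\Sigma^+}\|_F^2-\tfrac12\|H_\Sigma\|_F^2-\|\widetilde S_{\Sigma^-}\|_F^2 .$$

It follows that $\|H_{\Sigma^+}\|_F^2\le4+\beta_2/16$.

The support of $\Pi_\Lambda\Delta$ is covered by $\Sigma$, $\Sigma^+$ and the columns $\bar\Lambda$. By Claim A.1(1) and (4), the squares of the entries of $H$ on this support sum to at most

$$2+\Big(4+\frac{\beta_2}{16}\Big)+\Big(\frac{\beta_1}{16}+3\gamma|K|\Big)\le\frac\beta{16}+4r,$$

where we used $r\ge2$. Cauchy–Schwarz and (4) finish the proof. ∎

We now prove a converse to Lemma B.3.

**Lemma B.5.** $\tau\le\frac5{16}\beta+2r+2\sqrt{r\tau}+4\sqrt{r\beta}$.

*Proof.* Split $\mathbb R^K$ into orthogonal subspaces $F$ and $G$, where $F$ is spanned by the eigenvectors of $\Pi_KX\Pi_K$ with eigenvalue above $\frac12$. Then $\dim F\le2\gamma|K|$.

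Let $Q$ project onto the span of the columns of $\Pi_\Lambda L'$ and $\Pi_\Lambda B\Pi_F$. Its rank is at most $r+2\gamma|K|$. The matrix $V=\Pi_\Lambda-Q$ is also an orthogonal projection. Using $X=BH$ and (4),

$$\tau=\operatorname{tr}(\Pi_{\bar\Lambda}X)+\operatorname{tr}(QX)+\operatorname{tr}(VX)\le\frac\beta{16}+5\gamma|K|+r+\langle H,VB\rangle . \tag{5}$$

By (3) and the choice of $Q$,

$$VB=V\widetilde E+V\Delta+Y,\qquad\text{where } Y=VB\Pi_G .$$

We bound the inner product of $H$ with each of the three terms.

First, $\langle H,V\widetilde E\rangle\le\sqrt{r\tau}$.

Second, $\|QH\|_F\le\frac12\sqrt{\operatorname{rank}Q}\le\sqrt r$. So Lemma B.4 and (4) give

$$\langle H,V\Delta\rangle=\langle H,\Pi_\Lambda\Delta\rangle-\langle QH,\Pi_\Lambda\Delta\rangle\le\beta/4+3\sqrt{r\beta}.$$

Third, every $y\in G$ satisfies $y^\top Py\ge\frac12\|y\|^2$, and hence $\|Py\|\ge\frac12\|y\|$. The rows of $Y$ lie in $G$, so

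$$\|Y\|_F\le2\|YP\|_F=2\|VH-V(\widetilde E+\Delta)P\|_F\le2(\sqrt\tau+\sqrt r+\sqrt\beta).$$

Since $Y=Y\Pi_K$, Claim A.1(1) and (3) give

$$\langle H,Y\rangle\le\sqrt{\gamma|K|}\,\|Y\|_F\le\frac{\sqrt r}{32}(\sqrt\tau+\sqrt r+\sqrt\beta).$$

Substituting the three bounds into (5) proves the lemma. ∎

*Proof of Theorem B.1.* The running time follows from Lemma B.2. The rank, degree and support bounds hold by construction.

Put $x=\sqrt{\tau/r}$. Lemma B.3 gives $\beta/r\le\frac{16}{15}(x+2)^2$. Substituting this into Lemma B.5,

$$x^2\le\tfrac13(x+2)^2+2+2x+4.2(x+2).$$

Thus $\frac23x^2\le7.6x+11.8$, which forces $x\le13$. We conclude that

$$\tau\le169r=338k,\qquad \beta\le240r=480k .$$

Let $J=T\cup\bar\Lambda$, which contains $K$. Lemma B.2 gives $|T|\le12\tau/\gamma$. Together with (4), this shows that $|J|=O(kt)$.

We now return to $n\times m$ matrices. Outside $T$ all weights equal one, so $(A-S)_{-T}=(B_0)_{-T}$. Setting lines to zero does not increase any singular value. By Claim A.1(3),

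$$\|A_{-T}-\widehat S-\widehat L\|_F^2\le\tau=O(k).$$

Outside $J$, the entries of $S^*-\widehat S$ are entries of $\Pi_\Lambda\Delta$. So $\|(S^*-\widehat S)_{-J}\|_F^2\le\beta=O(k)$. Finally, $N^*_{-J}=0$, and so

$$(\widehat L-L^*)_{-J}=\big((S^*-\widehat S)+E-(A-\widehat S-\widehat L)\big)_{-J}.$$

Since $k<4\nu^2$ after scaling, all these norms are $O(\nu)$. ∎

## C Worst-case Approximation Guarantees

**Theorem C.1.** *Let $A$ be a rational matrix, let $\mathcal S$ be one of the classes (a), (b), (c) of Theorem 2.2, and let $\varepsilon,\eta\in(0,1]$. A deterministic algorithm finds $L$ and $S$ of the sizes stated there such that*

$$\|A-L-S\|_F^2\le(1+\varepsilon)\mathrm{OPT}+\eta^2 .$$

*Its running time is polynomial in the input size, $1/\varepsilon$ and $\log(1/\eta)$.*

We need an additive guarantee for decompositions whose two parts have bounded norm. Let $\mathcal F$ be a family of supports in which a member of maximum weight can be found in polynomial time.

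**Lemma C.2.** *Suppose $R=Z+Y+E$, where $\operatorname{rank}Z\le\rho$, the matrix $Y$ is supported on a member of $\mathcal F$, and $\|Z\|_F,\|Y\|_F\le a$. Given $R,\rho,a$ and $\ell\ge1$, in $\ell$ polynomial time steps we can find $Z'$ of rank at most $\ell\rho$, and $Y'$ supported on a union of $\ell$ members of $\mathcal F$, such that*

$$\|R-Z'-Y'\|_F^2\le\|E\|_F^2+\frac{64a^2}{\ell+2}.$$

*Proof.* Call a matrix an *atom* if it is a sum of two matrices that obey the constraints on $Z$ and $Y$. Atoms have norm at most $2a$. A linear function can be maximized over atoms with one singular value decomposition and one call to the algorithm for $\mathcal F$.

Start from $V_0=0$. Let the atom $G_j$ maximize $\langle R-V_j,\cdot\rangle$, and set $V_{j+1}=(1-\alpha_j)V_j+\alpha_jG_j$ with $\alpha_j=2/(j+2)$. Write $h_j=\|R-V_j\|_F^2-\|E\|_F^2$. Since $R-E$ is an atom,

$$2\langle R-V_j,G_j-V_j\rangle\ge2\langle R-V_j,R-V_j-E\rangle\ge h_j .$$

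Expanding the square gives $h_{j+1}\le(1-\alpha_j)h_j+16\alpha_j^2a^2$. By induction, $h_j\le64a^2/(j+2)$ for all $j\ge1$. The matrix $V_\ell$ is a combination of $\ell$ atoms, so it has the required form. ∎

*Proof of Theorem C.1.* Fix any $L^*$ of rank at most $k$ and any $S^\circ\in\mathcal S$, and let $E=A-L^*-S^\circ$. We may assume that $\|E\|_F\le\|A\|_F$.

The algorithm tries $\nu=\eta,2\eta,4\eta,\dots$, up to the first value that is at least $\|A\|_F$. It discards runs with $|T|>Ckt$ and returns the best remaining answer. We analyze the run with

$$\max\{\|E\|_F,\eta\}\le\nu<2\max\{\|E\|_F,\eta\}.$$

*Constant factor solution.* In cases (a) and (b), take $S^*=S^\circ$ and $N^*=0$. In case (b), let $\mathcal M$ be the given set of positions. In case (c), put $t=\lceil\sqrt{2s/k}\rceil$, so that $kt=O(\sqrt{ks})$ and $kt^2=O(s)$. At most $2s/t\le kt$ lines contain more than $t$ nonzero entries of $S^\circ$. Let $N^*$ be the part of $S^\circ$ on these lines, and let $S^*$ be the rest.

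In each case we have a $(k,t,\nu)$-decomposition. Apply Theorem B.1, and set

$$L_1=\widehat L+(A-A_{-T}).$$

This matrix has rank at most $338k+|T|=O(kt)$.

In cases (a) and (b), set $S_1=\widehat S$. In case (c), let $S_1$ keep the $s_1=\lceil132Ckt^2\rceil+s=O(s)$ entries of $\widehat S$ that are largest in absolute value. The matrix that equals $\widehat S$ on the lines $J$ and $S^*$ elsewhere has at most $s_1$ nonzero entries, and lies within $C\nu$ of $\widehat S$. So $\|S_1-\widehat S\|_F\le C\nu$.

In all three cases, the residual $R=A-L_1-S_1$ has $\|R\|_F\le2C\nu$.

*Refinement.* Put $Y=(S^\circ-S_1)_{-J}$. Then $\|Y\|_F\le2C\nu$. Its support belongs to the following family $\mathcal F$:

- in case (a), the sets of degree at most $133t$;
- in case (b), the subsets of $\mathcal M$;
- in case (c), the sets of size at most $s+s_1$.

Each family admits polynomial time maximization. Next put

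$$Z=R-Y-E=L^*-L_1+(S^\circ-S_1-Y).$$

The last term is supported on the lines $J$, so $\operatorname{rank}Z=O(kt)$. Also $\|Z\|_F\le(4C+1)\nu$.

Apply Lemma C.2 with $a=(4C+1)\nu$, $\rho=O(kt)$, and $\ell=O(1/\varepsilon)$ large enough that its additive term is at most $\varepsilon\nu^2/4$. The matrices $L=L_1+Z'$ and $S=S_1+Y'$ have the stated sizes, and

$$\|A-L-S\|_F^2\le\|E\|_F^2+\varepsilon\nu^2/4\le(1+\varepsilon)\|E\|_F^2+\eta^2 .$$

The algorithm does not depend on $L^*$ or $S^\circ$. Taking the infimum over them proves the theorem. ∎

## D Lower Bound on the Number of Lost Lines

**Proposition D.1.** *Let $kt\le\min\{n,m\}$ and $b>0$. There is a matrix $A$ with two decompositions (1), both with $E=0$, that has the following property. Suppose a matrix $\widehat L$ lies within Frobenius distance $b$ of each of the two low rank parts, in each case outside some set of $u$ lines. Then $u\ge kt/2$.*

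*Proof.* Let $A$ have $k$ disjoint $t\times t$ blocks along the diagonal, with every entry of a block equal to $3b$, and zeros elsewhere. It has rank $k$ and degree $t$. So both $(L^*,S^*)=(A,0)$ and $(L^*,S^*)=(0,A)$ satisfy (1).

Let $J$ be the union of the two sets of lines. By the triangle inequality, $\|A_{-J}\|_F\le2b$, and therefore $A_{-J}=0$. The matrix $A$ has $kt$ nonzero diagonal entries, and no line contains two of them. Hence $2u\ge|J|\ge kt$. ∎

Since $b$ is arbitrary, no finite error bound is possible with fewer than $kt/2$ lost lines. This matches Theorem B.1 up to a constant factor.
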